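\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\epsilon}

\title{Sketch or Iterate: Tight Round and Pass Bounds\\ for Canonical Correlation Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The leading canonical vectors of two matrices with $n$ columns can be found in one pass from a sketch with about $n^2$ entries, or in about $\eps^{-1/2}\log n$ passes by a Krylov method. We prove that no algorithm improves substantially on both. If two parties hold the matrices, the top canonical correlation is $1$, and the others are at most $\sigma$, then the $p$-round communication complexity of finding the top canonical vector is $n^2/T_p(1/\sigma)^2+n$, up to factors polynomial in $p$ and $\log n$. Here $T_p$ is the Chebyshev polynomial. Consequently, every streaming algorithm with $n^{2-\Omega(1)}$ bits of memory needs $\Omega(\eps^{-1/2}\log n)$ passes for CCA, PCA and spectral low-rank approximation, and $\Omega(\kappa\log(1/\delta))$ passes to solve least squares problems of condition number $\kappa$ to accuracy $\delta$. These bounds match the Lanczos and conjugate gradient methods, and they place no restriction on what the algorithm computes. The proof uses the Busemann--Straus--Grinberg inequality on sections of bodies to bound the growth of information in one round.
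\end{abstract}

\section{Introduction}

Canonical Correlation Analysis (CCA)~\cite{Hot36} finds the linear combinations of two sets of variables that are most strongly correlated. If the observations are the rows of two matrices, the answer is determined by the relative position of their column spaces. We use the following form of the definition~\cite{BG73}, for matrices of equal rank.

\begin{definition}\label{def:cca}
Let $A,B\in\R^{m\times n}$ have rank $n$ and column spaces $\cA,\cB$. There are orthonormal bases $a_1,\dots,a_n$ of $\cA$ and $b_1,\dots,b_n$ of $\cB$ such that $\ip{a_i}{b_j}=0$ for $i\ne j$ and the numbers $\sigma_i=\ip{a_i}{b_i}$ satisfy $\sigma_1\ge\dots\ge\sigma_n\ge0$. The $\sigma_i$ are the \emph{canonical correlations}, and the $a_i,b_i$ are \emph{canonical vectors}. Vectors $x,y\in\R^n$ are \emph{$\eps$-approximate top weights} if
\[
\frac{|\ip{Ax}{By}|}{\norm{Ax}\,\norm{By}}\ge\sigma_1-\eps .
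\]
\end{definition}

Large CCA problems are solved in two ways. Avron, Boutsidis, Toledo and Zouzias~\cite{ABTZ} showed that one can reduce the pair to $\tilde O(n/\eps^2)$ rows and solve the small problem. This reads the data once, but stores at least $n^2$ numbers. Iterative methods~\cite{GJKNS,AL17} store only a few vectors, but read the data many times. Even when $A$ and $B$ have orthonormal columns, the Lanczos method takes order $\eps^{-1/2}\log n$ passes~\cite{KW92}. The same choice arises for principal components and for least squares. We ask whether some other way of reducing the data, possibly nonlinear and adaptive, could use both subquadratic space and few passes.

\subsection{Main Result}

The answer is no. Our main result determines the trade-off for the following problem. Alice holds a subspace $\cA\subset\R^{20n}$ and Bob holds a subspace $\cB\subset\R^{20n}$, both of dimension $n$. They are promised that $\sigma_1=1$ and $\sigma_2\le\sigma$, so $\cA\cap\cB$ is spanned by a unit vector $u$. With probability at least $2/3$, one of them must output a unit vector $x$ with $\ip xu^2\ge1/2$. Let $R_p(n,\sigma)$ be the least number of bits with which a randomized protocol of $p$ messages can do this.

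\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that, for $n\ge10^4$, $1/2\le\sigma\le1-1/n$ and $1\le p\le\sqrt n$,
\[
c\left(\frac{n^2}{p\,T_p(1/\sigma)^2}+n\right)\ \le\ R_p(n,\sigma)\ \le\ Cp\log n\left(\frac{n^2}{T_p(1/\sigma)^2}+n\right),
\]
where $T_p$ is the Chebyshev polynomial of degree $p$.
\end{theorem}

The upper bound comes from block Chebyshev iteration. The lower bound shows that the convergence rate of that method is optimal among all protocols, including the constant in the exponent. For fixed $\sigma$ and $\gamma\in(0,1)$, the number of rounds needed with a budget of $n^{2-\gamma}$ bits is
\[
(1+o(1))\,\frac{\gamma\ln n}{2\operatorname{arccosh}(1/\sigma)} .
\]

In Section~\ref{sec:streams} we deduce lower bounds for algorithms that make passes over the rows of a matrix with $d$ columns. Suppose that the memory has at most $d^{2-\gamma}$ bits, that $1/\eps$ and $\kappa$ are at most $d^{\gamma/4}$, and that $\delta\ge1/d$.
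\begin{itemize}
\item Computing $\eps$-approximate top weights takes $\Omega(\gamma\,\eps^{-1/2}\log d)$ passes. So does computing an $\eps$-approximate top principal component, or a $(1+\eps)$-optimal rank-one approximation in the spectral norm.
\item Solving a least squares problem of condition number $\kappa$ to relative error $\delta$ takes $\Omega(\gamma\,\kappa\log(1/\delta))$ passes.
\end{itemize}
For fixed $\gamma$ these are the pass counts of the Lanczos method~\cite{KW92,MM15} and of conjugate gradients on the normal equations. Section~\ref{sec:values} proves the first bound also for computing the number $\sigma_1$ to high accuracy, when there is a spectral gap of size $\eps$.

\subsection{Related Work}

Krylov methods are known to be optimal, or nearly so, when access to the input is restricted. For matrix--vector queries this was shown for PCA by Simchowitz, El Alaoui and Recht~\cite{SER18}, for spectral low-rank approximation by Bakshi and Narayanan~\cite{BN23}, and for linear systems in~\cite{BHSW20,DEM26}. Kacham and Woodruff~\cite{KW23} allow $n^{2-\gamma}$ arbitrary linear measurements per round, and show that $\Omega(\log n/\log\log n)$ rounds are needed to recover a planted low-rank matrix. We take from~\cite{SER18} the plan of planting a vector and showing that knowledge of it grows at most geometrically. These results do not cover streaming algorithms, which see every entry and may store any function of the entries.

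In distributed optimization, Arjevani and Shamir~\cite{AS15} proved the accelerated lower bound on rounds under a structural assumption on how iterates are formed. Without that assumption they proved a quadratic communication bound for one round. Theorem~\ref{thm:ls} gives the accelerated bound for quadratic objectives with no such assumption. Dagan, Kur and Shamir~\cite{DKS19} proved quadratic communication and space bounds for approximate null vectors and for regression, also using random subspaces. Their instances are ill-conditioned. Our instances have a spectral gap, and for a constant gap they can be solved with $\tilde O(n)$ bits in total, so the number of rounds must enter the argument. Price and Xun~\cite{PX24} prove one-pass lower bounds for streaming PCA.

For CCA itself, \cite{ABTZ} used communication complexity to show that their reduction cannot achieve relative error. When one subspace is a line, estimating $\sigma_1$ contains the vector-in-subspace problem. Klartag and Regev~\cite{KR11} studied that problem through the spherical Radon transform, and Wang~\cite{Wan26} recently proved that its complexity is $\Theta(\sqrt n)$. There, additional rounds do not help.

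Our geometric tool is an inequality of Busemann and Straus~\cite{BS60} and Grinberg~\cite{Gri91}. We pass to its entropy form by the duality used for Brascamp--Lieb inequalities in~\cite{CC09}. Splitting the information in a transcript according to the speaker is a standard device; see for example~\cite{HLPS19}. To our knowledge, this inequality has not been used before to bound rounds of communication.

\section{Preliminaries}

We write $\norm\cdot$ for the Euclidean and spectral norms, and $P_V$ for the orthogonal projector onto a subspace $V$. For $0<\sigma<1$ we put
\[
\lambda=\frac{1+\sqrt{1-\sigma^2}}{\sigma}=e^{\operatorname{arccosh}(1/\sigma)},
\qquad\text{so that}\qquad T_p(1/\sigma)=\frac{\lambda^p+\lambda^{-p}}2 .
\]
In Definition~\ref{def:cca} we have $P_\cB a_i=\sigma_ib_i$ and $P_\cA b_i=\sigma_ia_i$. Hence the nonzero eigenvalues of $P_\cA+P_\cB$ are the nonzero numbers among $1\pm\sigma_i$.

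\subsection{Protocols and Streams}

In a $p$-round protocol, Alice and Bob alternately send self-delimiting binary messages $M_1,\dots,M_p$. Each message is a function of the sender's input, the earlier messages and a shared random string. We write $\Pi_t=(M_1,\dots,M_t)$ and $\Pi=\Pi_p$. The cost is the maximum total length. A designated party computes the output from its own input, $\Pi$ and the random string. Inputs are real, and all maps are Borel measurable.

A streaming algorithm reads the rows of its input $L$ times in the same order, keeps $S$ bits between rows, and computes its output from its final state. Computation and random bits are free. If Alice holds an initial segment of the rows and Bob holds the rest, they can simulate the algorithm with $2L$ messages of $S$ bits each.

\subsection{Information}

Entropy $H$, mutual information $I$ and relative entropy $D$ are measured in nats. We use the Gibbs inequality: for probability measures $\nu,\mu$ and a bounded function $\phi\ge0$,
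\begin{equation}\label{eq:gibbs}
\E_\nu\ln\phi\le D(\nu\,\|\,\mu)+\ln\E_\mu\phi .
\end{equation}

\subsection{Random Subspaces}

For a function $\phi$ on the unit sphere of $\R^m$ and a subspace $\cA$, let $\bar\phi(\cA)$ be the average of $\phi$ over the unit sphere of $\cA$.

\begin{lemma}[Busemann--Straus--Grinberg inequality]\label{lem:bsg}
Let $1\le n<m$. Let $\cA$ be a uniformly random $n$-dimensional subspace of $\R^m$, and let $u$ be a uniformly random unit vector. For every bounded Borel function $\phi\ge0$,
\[
\E\,\bar\phi(\cA)^m\le\bigl(\E\,\phi(u)^{m/n}\bigr)^n .
\]
\end{lemma}
\begin{proof}
Let $\omega_j$ be the volume of the unit ball of $\R^j$. The inequality of~\cite{BS60,Gri91} is
\[
\E\operatorname{vol}_n(K\cap\cA)^m\le\frac{\omega_n^m}{\omega_m^n}\operatorname{vol}_m(K)^n .
\]
It holds for every bounded Borel set $K\subset\R^m$~\cite{Gar07,DPP16}. Take $K=\{tv:\norm v=1,\ 0\le t\le\phi(v)^{1/n}\}$. In polar coordinates, $\operatorname{vol}_n(K\cap\cA)=\omega_n\bar\phi(\cA)$ and $\operatorname{vol}_m(K)=\omega_m\E\phi(u)^{m/n}$.
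\end{proof}

\begin{lemma}[Gordon~\cite{Gor88}]\label{lem:gordon}
Let $W$ be a nonempty closed set of unit vectors in $\R^N$. Let $\Gamma\in\R^{j\times N}$, $h\in\R^N$ and $h'\in\R^j$ have independent standard Gaussian entries. Then
\[
\E\min_{x\in W}\norm{\Gamma x}\ge\E\norm{h'}-\E\max_{x\in W}\ip hx .
\]
\end{lemma}

We also use Gaussian concentration. A $1$-Lipschitz function of a standard Gaussian vector has variance at most $1$, and it falls $t$ or more below its mean with probability at most $e^{-t^2/2}$.

\section{Information Bounds for a Vector in a Subspace}\label{sec:info}

This section contains two technical lemmas. The first is the key step. It compares what a message tells an outsider about a vector $u$ with what it tells someone who already knows a subspace containing $u$.

\begin{lemma}\label{lem:key}
Let $\cA$ be a uniformly random $n$-dimensional subspace of $\R^m$, where $n<m$, and let $u$ be a uniformly random unit vector in $\cA$. Let $Z$ be any random variable, jointly distributed with $(u,\cA)$, that takes finitely many values. Then
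\[
n\,I(u;Z)\le m\,I(u;Z\mid\cA)+I(\cA;Z).
\]
\end{lemma}
\begin{proof}
Fix a value $z$ of positive probability, and write $\E_z$ for expectation given $Z=z$. Let $f$ be the density of $u$ given $Z=z$ with respect to the uniform measure. It is bounded by $1/\Pr[Z=z]$. Define three relative entropies, each with respect to the appropriate uniform measure:
\begin{itemize}
\item $D_1=\E_z\ln f(u)$ is that of $u$ given $Z=z$;
\item $D_2(\cA)$ is that of $u$ given $\cA$ and $Z=z$, on the unit sphere of $\cA$;
\item $D_3$ is that of $\cA$ given $Z=z$.
\end{itemize}
Put $\phi=f^{n/m}$. Applying~\eqref{eq:gibbs} on the unit sphere of $\cA$ and averaging over $\cA$ gives
\[
\frac nm D_1=\E_z\ln\phi(u)\le\E_zD_2(\cA)+\E_z\ln\bar\phi(\cA).
\]
Now apply~\eqref{eq:gibbs} to the law of $\cA$ and the function $\bar\phi^m$. By Lemma~\ref{lem:bsg},
\[
m\,\E_z\ln\bar\phi(\cA)\le D_3+\ln\E\,\bar\phi(\cA)^m\le D_3+n\ln\E f(u)=D_3 .
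\]
So $nD_1\le m\,\E_zD_2(\cA)+D_3$. Averaging over $z$ turns these three terms into the three mutual informations in the statement.
\end{proof}

The second lemma is standard. It converts a bound on information into a bound on overlap.

\begin{lemma}\label{lem:overlap}
Let $v$ be a uniformly random unit vector in $\R^N$, and let $Z$ take finitely many values. Let $V$ be a random subspace of dimension at most $r$ that is independent of $v$ given $Z$. Then
\[
\E\norm{P_Vv}^2\le\frac{4I(v;Z)+2r}{N}.
\]
\end{lemma}
\begin{proof}
A standard Gaussian vector can be written as $h=\rho v$, with $\rho$ independent of $v$ and $\E\rho^2=N$. For a fixed subspace $V$, Jensen's inequality gives
\[
\E\exp\bigl(N\norm{P_Vv}^2/4\bigr)\le\E\exp\bigl(\norm{P_Vh}^2/4\bigr)\le2^{r/2}.
\]
Apply~\eqref{eq:gibbs} to the law of $v$ given $(Z,V)$, and average.
\end{proof}

\section{CCA of Randomly Intersecting Pairs}\label{sec:lower}

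Our hard instances are pairs of subspaces that share a line and are otherwise random.

\begin{definition}
Let $m\ge2n$. An \emph{$(m,n)$-intersecting pair} is drawn as follows. Choose a uniformly random unit vector $u\in\R^m$. Given $u$, choose $\cA$ and $\cB$ independently and uniformly among the $n$-dimensional subspaces that contain $u$. Alice receives $\cA$ and Bob receives $\cB$.
\end{definition}

By rotation invariance, $(u,\cA)$ and $(u,\cB)$ both have the distribution in Lemma~\ref{lem:key}.

\begin{theorem}\label{thm:growth}
Let $g=(m-n)/n$ and $G=1+g+\dots+g^{p-1}$. Run a deterministic $p$-round protocol of cost $k$ on an $(m,n)$-intersecting pair, and let $x$ be a vector of norm at most $1$ output by either party. Then:
\begin{enumerate}[(a)]
\item (Information) $\displaystyle I(u;\Pi)\le\frac{2kG}{n}$.
\item (Overlap) $\displaystyle \E\ip ux^2\le\min\Bigl\{\frac{3kG}{n^2},\frac{3k}{n}\Bigr\}+\frac2n$.
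\end{enumerate}
Part (b) also holds for randomized protocols.
\end{theorem}
\begin{proof}
Let $\alpha_t$ be the sum of $I(u;M_s\mid\Pi_{s-1})$ over Alice's messages with $s\le t$, and let $\beta_t$ be the same sum over Bob's messages. By the chain rule, $I(u;\Pi_t)=\alpha_t+\beta_t$. We first show that
\begin{equation}\label{eq:internal}
I(u;\Pi_t\mid\cA)\le\beta_t .
\end{equation}
The left side equals $\sum_{s\le t}I(u;M_s\mid\cA,\Pi_{s-1})$. If Alice sends $M_s$, the term is zero. Suppose that Bob sends it. The inputs are independent given $u$, and each value of $\Pi_{s-1}$ corresponds to a product set of inputs. So the inputs remain independent given $(u,\Pi_{s-1})$. Since $M_s$ is a function of $(\cB,\Pi_{s-1})$, we get
\begin{align*}
I(u;M_s\mid\cA,\Pi_{s-1})&=H(M_s\mid\cA,\Pi_{s-1})-H(M_s\mid u,\Pi_{s-1})\\
&\le H(M_s\mid\Pi_{s-1})-H(M_s\mid u,\Pi_{s-1})=I(u;M_s\mid\Pi_{s-1}).
\end{align*}
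This proves~\eqref{eq:internal}.

\medskip\noindent{\bf Proof of (a).}
Apply Lemma~\ref{lem:key} with $Z=\Pi_t$. By~\eqref{eq:internal} and the bound $I(\cA;\Pi_t)\le k\ln2$, we have $n(\alpha_t+\beta_t)\le m\beta_t+k\ln2$. The same argument applies with the parties exchanged. Thus, for every $t$,
\[
\alpha_t\le g\beta_t+\frac{k\ln2}{n}\qquad\text{and}\qquad\beta_t\le g\alpha_t+\frac{k\ln2}{n}.
\]
If Alice sends $M_t$, then $\beta_t=\beta_{t-1}$ and we use the first inequality. If Bob sends it, then $\alpha_t=\alpha_{t-1}$ and we use the second. Since $g\ge1$, in both cases
\[
\max(\alpha_t,\beta_t)\le g\max(\alpha_{t-1},\beta_{t-1})+\frac{k\ln2}{n}.
\]
As $\alpha_0=\beta_0=0$, it follows that $\max(\alpha_p,\beta_p)\le kG\ln2/n$. This gives (a).

\medskip\noindent{\bf Proof of (b).}
By symmetry, assume that Alice outputs $x$. Condition on $\cA$. Then $u$ is a uniformly random unit vector in an $n$-dimensional space, and $V=\operatorname{span}(P_\cA x)$ is a function of $\Pi$. Moreover $\ip ux^2\le\norm{P_Vu}^2$. Lemma~\ref{lem:overlap} and~\eqref{eq:internal} give
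\[
\E\ip ux^2\le\frac{4\beta_p+2}{n}.
\]
We have $\beta_p\le kG\ln2/n$ and $\beta_p\le H(\Pi)\le k\ln 2$, and $4\ln2<3$. For a randomized protocol, average over the random string.
\end{proof}

The growth factor $g$ also governs the spectral gap of the instance. The limiting value of $\sigma_2$ is known from the theory of Jacobi matrices~\cite{Joh08}. We need a nonasymptotic bound.

\begin{lemma}\label{lem:gap}
Let $n\ge10^4$ and $1/2\le\sigma<1$, and put $m=n+\lceil\lambda^2(\sqrt n+12)^2\rceil$. Then $2n\le m\le20n$ and
\[
g=\frac{m-n}{n}\le\lambda^2e^{26/\sqrt n}.
\]
With probability at least $0.99$, an $(m,n)$-intersecting pair has $\sigma_2\le\sigma$.
\end{lemma}
\begin{proof}
The bounds on $m$ and $g$ follow from $1\le\lambda^2<14$ and $m-n\le\lambda^2(\sqrt n+13)^2$.

The number $\sigma_2$ is the top canonical correlation of $\cA'=\cA\cap u^\perp$ and $\cB'=\cB\cap u^\perp$. Fix $u$ and $\cA'$, and identify $u^\perp$ with $\R^{m-1}$. Then $\cB'$ is distributed as the kernel of a Gaussian matrix $\Gamma\in\R^{(m-n)\times(m-1)}$. Let $W$ be the set of unit vectors $x$ with $\norm{P_{\cA'}x}\ge\sigma$. If $\sigma_2>\sigma$, then $\min_{x\in W}\norm{\Gamma x}=0$.

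Let $h_1$ and $h_2$ be the components of a Gaussian vector $h$ in $\cA'$ and in its complement. Their dimensions are $n-1$ and $m-n$. We have
\[
\max_{x\in W}\ip hx=\Phi(\norm{h_1},\norm{h_2}),\qquad
\Phi(a,b)=\max_{\sigma\le s\le1}\bigl(sa+\sqrt{1-s^2}\,b\bigr).
\]
The function $\Phi$ is monotone and $1$-Lipschitz, and each $\norm{h_i}$ has variance at most $1$. So the mean of this maximum is at most $\Phi(\sqrt n,\sqrt{m-n})+\sqrt2$. Since $m\ge\lambda^2n\ge n/\sigma^2$, the maximum defining $\Phi(\sqrt n,\sqrt{m-n})$ is attained at $s=\sigma$. Lemma~\ref{lem:gordon} and the identity $1-\sqrt{1-\sigma^2}=\sigma/\lambda$ now give
\[
\E\min_{x\in W}\norm{\Gamma x}\ge\sigma\Bigl(\frac{\sqrt{m-n}}{\lambda}-\sqrt n\Bigr)-1-\sqrt2\ge12\sigma-1-\sqrt2>3.5 .
\]
The minimum is a $1$-Lipschitz function of $\Gamma$. It therefore vanishes with probability at most $e^{-3.5^2/2}<0.01$.
\end{proof}

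\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Take the intersecting pair of Lemma~\ref{lem:gap}, and embed it in $\R^{20n}$ by appending zeros. A correct protocol achieves $\E\ip ux^2\ge0.99\cdot\frac23\cdot\frac12=0.33$. By Theorem~\ref{thm:growth}(b), $k\ge n^2/(10G)$ and $k\ge n/10$. For $p\le\sqrt n$,
\[
G\le pg^p\le e^{26}p\lambda^{2p}\le4e^{26}p\,T_p(1/\sigma)^2 .\qedhere
\]
\end{proof}

For the applications we need a version in terms of the gap.

\begin{corollary}\label{cor:gap}
Let $n\ge10^4$ and $1/n\le\theta\le1/2$, and take the intersecting pair of Lemma~\ref{lem:gap} with $\sigma=1-\theta$. Consider a protocol with $p$ messages of at most $S$ bits each, and put
\[
\Delta=\frac{3S\,e^{32p\sqrt\theta}}{\theta n^2}.
\]
Then $\E\ip ux^2\le\Delta+2/n$. If the protocol is deterministic, then also $I(u;\Pi)\le\Delta n$.
\end{corollary}
\begin{proof}
From $\cosh t\ge1+t^2/2$ we get $\ln\lambda\le\sqrt{2\theta/\sigma}\le2\sqrt\theta$. Also $1/\sqrt n\le\sqrt\theta$, so $g\le e^{30\sqrt\theta}$. Therefore
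\[
kG\le Sp^2e^{30p\sqrt\theta}\le(S/\theta)\,e^{32p\sqrt\theta}.
\]
Now apply Theorem~\ref{thm:growth}.
\end{proof}

\section{A Matching Protocol}\label{sec:upper}

Algorithm~\ref{alg:cheb} is the classical block Chebyshev iteration, with the block size chosen according to the number of rounds. Let $P_t=P_\cA$ for even $t$ and $P_t=P_\cB$ for odd $t$.

\begin{algorithm}[t]
\caption{Block Chebyshev CCA}\label{alg:cheb}
\begin{algorithmic}[1]
\STATE {\bf Input:} subspaces $\cA,\cB\subset\R^{20n}$ of dimension $n$ with $\sigma_1=1$, $\sigma_2\le\sigma$, and a round limit $p$.
\STATE Let $q$ be the least $t$ such that $t=p$ or $T_t(1/\sigma)\ge\sqrt n$. Put $T=T_q(1/\sigma)$.
\STATE If $T<100$, Alice sends a rounded orthonormal basis of $\cA$, and Bob outputs the top canonical vector. Otherwise put $r=\lceil10^4n/T^2\rceil$ and continue.
\STATE Alice draws a Gaussian matrix $\Gamma\in\R^{20n\times r}$ and forms $X_0=P_0\Gamma$.
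\STATE For $t=0,\dots,q-1$, the holder of $X_t$ sends a rounded copy $\tilde X_t$. The receiver forms $X_1=\sigma^{-1}P_1\tilde X_0$ if $t=0$, and $X_{t+1}=2\sigma^{-1}P_{t+1}\tilde X_t-X_{t-1}$ otherwise.
\STATE The holder of $X_q$ outputs a top left singular vector of $X_q$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Suppose first that $T<100$. The gap is at least $1/n$, so $O(\log n)$ bits per entry suffice in line 3. The cost is $O(n^2\log n)$. In this case $q=p$, so the cost is within the stated bound.

Now let $T\ge100$. Since $T_{t+1}(1/\sigma)\le4T_t(1/\sigma)$, we have $T\le4\sqrt n$, and hence $625\le r\le n$. Put $\gamma_i=\Gamma\T a_i$; these are independent standard Gaussian vectors in $\R^r$. Without rounding, the Chebyshev recurrence gives
\[
X_t=\sum_iT_t(\sigma_i/\sigma)\,a_i\gamma_i\T
\]
for even $t$, and the same formula with $b_i$ in place of $a_i$ for odd $t$. With probability at least $2/3$, both $\norm{\gamma_1}\ge\sqrt r/2$ and $\norm{X_0}\le3\sqrt n$. Assume that this holds. For $i\ge2$ we have $|T_q(\sigma_i/\sigma)|\le1$. So $X_q=uw\T+E$, where $\norm w\ge T\sqrt r/2\ge50\sqrt n$ and $\norm E\le3\sqrt n$.

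Round each message with spectral error at most $n^{-3}$. This injects an error of norm at most $4n^{-3}$ into the receiver's subspace. After $s$ further steps, its $i$th component has been multiplied by $U_s(\sigma_i/\sigma)$, where $U_s$ is the Chebyshev polynomial of the second kind. These factors are at most $(s+1)\lambda^s\le2qT\le8n$ in absolute value. The total error is thus below $1$, and with rounding we have $\norm E\le4\sqrt n$. The output $x$ satisfies
\[
|\ip xu|\,\norm w\ge\norm{X_q}-\norm E\ge\norm w-2\norm E,
\]
so $\ip xu^2\ge0.84^2>1/2$.

\medskip\noindent{\bf Communication analysis.}
On the event above, all entries are $O(n)$. The parties clip entries to this range, so each entry takes $O(\log n)$ bits. There are at most $p$ messages with $20nr$ entries each, and $r=O(n/T_p(1/\sigma)^2+1)$.
\end{proof}

\section{Pass Bounds for CCA and Other Problems}\label{sec:streams}

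In Theorem~\ref{thm:main} each party holds one of the two matrices. In applications it is more common to receive whole observations, that is, rows of the pair $(A,B)$. The following construction handles that case.

For a symmetric $d\times d$ matrix $F$ with $0\preceq F\preceq I$, define two blocks of $3d$ rows:
\[
A_F=\begin{pmatrix}F^{1/2}\\(I-F)^{1/2}\\0\end{pmatrix},\qquad
B_F=\begin{pmatrix}F^{1/2}\\0\\(I-F)^{1/2}\end{pmatrix}.
\]
Stacking the blocks for $F_1,\dots,F_j$ gives a pair with $A\T A=B\T B=jI$ and $A\T B=\sum_iF_i$. Its canonical correlations are the eigenvalues of $\frac1j\sum_iF_i$.

In this section and the next, $n=\lfloor d/40\rfloor$. We use the intersecting pair of Corollary~\ref{cor:gap}, embedded by appending zeros, and we write $P=P_\cA$ and $Q=P_\cB$. With probability at least $0.99$,
\begin{equation}\label{eq:spec}
(P+Q)u=2u,\qquad\text{and all other eigenvalues of }P+Q\text{ lie in }[0,2-\theta].
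\end{equation}

\begin{theorem}\label{thm:stream}
There are absolute constants $c,C>0$ with the following property. Let $0<\eps\le1/16$ and $d\le S\le\eps d^2/C$. Consider a streaming algorithm with $S$ bits of memory that succeeds with probability at least $2/3$ on every input with $d$ columns per matrix and at most $6d$ rows. It needs at least $c\,\eps^{-1/2}\ln(\eps d^2/S)$ passes for each of the following tasks.
\begin{enumerate}[(a)]
\item (CCA) Output $\eps$-approximate top weights of $(A,B)$, even if $A\T A=B\T B=2I$.
\item (PCA) Output a unit vector $x$ with $\norm{Mx}^2\ge(1-\eps)\norm M^2$.
\end{enumerate}
If $S\le\eps^2d^2/C$, it needs at least $c\,\eps^{-1/2}\ln(\eps^2d^2/S)$ passes for the following task.
\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item (Low-rank approximation) Output a unit vector $x$ with $\norm{M-Mxx\T}\le(1+\eps)s_2(M)$, where $s_2$ is the second singular value.
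\end{enumerate}
\end{theorem}
\begin{proof}
Take $\theta=8\eps$. The hypotheses give $\eps\ge C/d$, so Corollary~\ref{cor:gap} applies when $C$ is large. Put $K=(P+Q)/2$. Under~\eqref{eq:spec}, every unit vector $x$ satisfies
\begin{equation}\label{eq:ray}
\norm{Kx}^2\le x\T Kx\le1-4\eps\bigl(1-\ip ux^2\bigr).
\end{equation}

For (a), Alice streams $(A_P,B_P)$ and Bob streams $(A_Q,B_Q)$. Normalize the output weights $x,y$ to unit length. Then $|x\T Ky|\ge1-\eps$, so $\norm{Kx}^2\ge1-2\eps$. By~\eqref{eq:ray}, $\ip ux^2\ge1/2$.

For (b), Alice streams the rows of $P/\sqrt2$ and Bob streams those of $Q/\sqrt2$. Then $M\T M=K$, and~\eqref{eq:ray} gives $\ip ux^2\ge3/4$.

In both cases $\E\ip ux^2\ge0.33$. If there are $L$ passes, Corollary~\ref{cor:gap} with $p=2L$ gives $\Delta\ge0.3$. Taking logarithms proves the bound.

For (c), use the same matrix $M$. Since $K\succeq uu\T$,
\[
1-\ip ux^2\le\norm{M-Mxx\T}^2\le(1+\eps)^2(1-4\eps)\le1-2\eps .
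\]
So $\E\ip ux^2\ge1.32\,\eps$. Since $2/n\le0.3\,\eps$ for large $C$, we get $\Delta\ge\eps$, and the bound follows.
\end{proof}

The bound can be polynomial in $d$. For example, with $d^{2-\gamma}$ bits, where $0<\gamma<1$, CCA with $\eps=Cd^{-\gamma}$ takes $\Omega(d^{\gamma/2})$ passes.

\begin{theorem}\label{thm:ls}
There is an absolute constant $c>0$ with the following property. Fix $\gamma\in(0,1]$, let $d$ be sufficiently large, and let $3\le\kappa\le d^{\gamma/4}$ and $1/d\le\delta\le1/9$. Consider a streaming algorithm with at most $d^{2-\gamma}$ bits of memory. Suppose that, given the rows of $(M,b)$ with $M\in\R^{3d\times d}$ of condition number at most $\kappa$, it outputs with probability at least $2/3$ a vector $\hat x$ such that
\[
\norm{\hat x-x^*}\le\delta\norm{x^*},\qquad x^*=\arg\min_x\norm{Mx-b}.
\]
Then it makes at least $c\,\gamma\,\kappa\ln(1/\delta)$ passes.
\end{theorem}
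\begin{proof}
Let $L$ be the number of passes. Put $\theta=4/(\kappa^2-1)$, which lies in $[1/n,1/2]$, and put $N=2I-P-Q$. Under~\eqref{eq:spec} we have $Nu=0$, and the other eigenvalues of $N$ lie in $[\theta,2]$. We will find $u$ by solving several shifted systems in parallel.

\medskip\noindent{\bf One shifted system.}
Bob draws a uniformly random unit vector $y\in\R^d$. For $\mu\in[\theta/2,\theta]$, consider
\[
M=\begin{pmatrix}I-P\\I-Q\\\sqrt\mu\,I\end{pmatrix},\qquad
b=\begin{pmatrix}0\\0\\\sqrt\mu\,y\end{pmatrix}.
\]
Alice holds the first block of rows and Bob holds the others. Since $M\T M=N+\mu I$, the condition number is at most $\sqrt{1+4/\theta}=\kappa$. The solution is $x^*=\mu(N+\mu I)^{-1}y$, and it has norm at most $1$.

The parties compute $x^*$ to accuracy $\tau=d^{-5}$ by iterative refinement, starting from $x^{(0)}=0$. When both know $x^{(s)}$, each can form its own rows of $b-Mx^{(s)}$. The least squares solution for this right-hand side is $x^*-x^{(s)}$. They run $O(\log d)$ independent copies of the algorithm in parallel. Bob selects an output whose median distance to the outputs is least. With probability at least $1-1/d$, its error is at most $3\delta\norm{x^*-x^{(s)}}$. He adds it to $x^{(s)}$, clips the entries to $[-1,1]$, rounds with error at most $\tau/4$, and sends the result $x^{(s+1)}$ to Alice. Since $3\delta\le\sqrt\delta$,
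\[
\norm{x^{(s+1)}-x^*}\le\sqrt\delta\,\norm{x^{(s)}-x^*}+\tau/4 .
\]
Each step takes $2L$ messages. Accuracy $\tau$ is reached after $w=O(\ln d/\ln(1/\delta))$ steps.

\medskip\noindent{\bf Combining the shifts.}
Let $J=\lceil\log_2(10d)\rceil$ and $\mu_i=\theta(J+i)/(2J)$ for $1\le i\le J$. Consider the rational function
\[
\rho(z)=\prod_{i=1}^J\frac{\mu_i}{z+\mu_i}=\sum_{i=1}^Jc_i\frac{\mu_i}{z+\mu_i},
\qquad c_i=\prod_{j\ne i}\frac{\mu_j}{\mu_j-\mu_i}.
\]
We have $\rho(0)=1$, and $0\le\rho(z)\le2^{-J}\le1/(10d)$ for $z\ge\theta$. The coefficients satisfy
\[
\sum_i|c_i|\le\sum_i\frac{(2J)^{J-1}}{(i-1)!\,(J-i)!}=\frac{(4J)^{J-1}}{(J-1)!}\le11^J=O(d^{3.5}).
\]
The parties solve all $J$ shifted systems in parallel. Bob then obtains $\rho(N)y$ with error at most $11^J\tau\le1/(10d)$. His vector is therefore within $1/(5d)$ of $\ip uy\,u$. Except with probability $O(d^{-1/2})$, we have $|\ip uy|\ge1/d$. In that case the normalized vector $x$ satisfies $\ip ux^2\ge24/25$.

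The whole protocol succeeds with probability $0.99-o(1)$. It has $2Lw$ messages of $O(d^{2-\gamma}\log^2d)$ bits each. Since $\theta\ge d^{-\gamma/2}$, Corollary~\ref{cor:gap} gives $e^{64Lw\sqrt\theta}\ge d^{\gamma/3}$ for large $d$. As $\sqrt\theta=O(1/\kappa)$, this is the stated bound.
\end{proof}

Both proofs use the algorithm only through the two-party protocol that simulates it. The same bounds therefore hold for the number of rounds when the rows are split between two machines and each message has at most the stated number of bits.

\section{Correlations vs.\ Weights}\label{sec:values}

The bounds so far concern vectors. We now show that the number $\sigma_1$ is just as hard to compute when it is wanted to high accuracy. The instances satisfy $A\T A=B\T B=5I$ and $\sigma_3\le\sigma_1-\eps$. On such inputs a block Krylov method finds $\sigma_1$ to accuracy $1/\mathrm{poly}(d)$ in $O(\eps^{-1/2}\log d)$ passes.

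\begin{theorem}\label{thm:value}
There are absolute constants $c,C>0$ with the following property. Let $d$ be even, $0<\eps\le1/16$ and $d\le S\le\eps d^2/C$. Suppose that a streaming algorithm with $S$ bits of memory estimates $\sigma_1$ within $\eps/(10^5d)$, with probability at least $2/3$, for all $A,B\in\R^{15d\times d}$ with $A\T A=B\T B=5I$ and $\sigma_3\le\sigma_1-\eps$. Then it makes at least $c\,\eps^{-1/2}\ln(\eps d^2/S)$ passes.
\end{theorem}
\begin{proof}
Take two independent $(m,n)$-intersecting pairs with $\theta=8\eps$, embedded in $\R^{d/2}$ in the same way. Denote their data by $(u,P,Q)$ and $(u',P',Q')$. Put $\tau=\eps/(200\sqrt m)$. Stream the five blocks of rows associated with
\[
\begin{pmatrix}P&0\\0&0\end{pmatrix},\quad
\begin{pmatrix}Q&0\\0&0\end{pmatrix},\quad
\begin{pmatrix}0&0\\0&P'\end{pmatrix},\quad
\begin{pmatrix}0&0\\0&Q'\end{pmatrix},\quad
\tau\begin{pmatrix}I&I\\I&I\end{pmatrix}.
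\]

\medskip\noindent{\bf The value determines $|\ip u{u'}|$.}
With probability at least $0.98$, both pairs satisfy~\eqref{eq:spec}. The sum of the first four matrices then has eigenvalue $2$ on $Y=\operatorname{span}\{(u,0),(0,u')\}$, and its other eigenvalues are at most $2-8\eps$. The fifth matrix is positive semidefinite with norm $2\tau$. Its largest Rayleigh quotient on $Y$ is $\tau(1+|\ip u{u'}|)$. Hence $\sigma_1-\sigma_3\ge(8\eps-2\tau)/5\ge\eps$. Splitting a unit vector into a component in $Y$ and an orthogonal component of length $t$, we also get
\[
0\le5\sigma_1-2-\tau\bigl(1+|\ip u{u'}|\bigr)\le\max_t\bigl(4\tau t-6\eps t^2\bigr)\le\frac{\tau^2}{\eps}.
\]
Since $m\le d/2$, the output of the algorithm yields a number $z$ with
\begin{equation}\label{eq:est}
\bigl||\ip u{u'}|-z\bigr|\le\frac1{100\sqrt m}
\end{equation}
with probability at least $0.65$. Fix the random string so that this remains true.

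Let $\Pi$ consist of the memory states at all block boundaries in all $L$ passes. Then $z$ is a function of $\Pi$. Each value of $\Pi$ corresponds to a product of a condition on the first pair and a condition on the second. So $u$ and $u'$ are independent given $\Pi$. If the second pair is fixed, then $\Pi$ is determined by the transcript of a protocol on the first pair with $2L$ messages of $S$ bits. Corollary~\ref{cor:gap} therefore gives
\[
I(u;\Pi)\le I(u;\Pi\mid P',Q')\le\Delta n,
\]
and likewise for $u'$. It suffices to show that $\Delta>10^{-4}$. Suppose not, so that both informations are at most $m/10^4$.

\medskip\noindent{\bf So little information cannot give~\eqref{eq:est}.}
Let $r=\lfloor m/100\rfloor$. Given $\Pi$, draw $v_1,\dots,v_r$ from the conditional law of $u'$, independently of each other and of $u$. Let $V_i=\operatorname{span}(v_1,\dots,v_{i-1})$. Let $\xi_i$ be the indicator of the event
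\[
\norm{P_{V_i}u}^2\le\frac34,\qquad\norm{P_{V_i}v_i}^2\le\frac34,\qquad
\bigl||\ip u{v_i}|-z\bigr|\le\frac1{100\sqrt m}.
\]
By Lemma~\ref{lem:overlap} and Markov's inequality, each of the first two conditions fails with probability at most $0.03$. The triple $(\Pi,u,v_i)$ has the same law as $(\Pi,u,u')$. Hence $\E\xi_i\ge0.59$.

Now fix $z$ and $v_1,\dots,v_r$, and let $u$ be uniformly distributed instead. Condition on $P_{V_i}u$, which determines $\xi_1,\dots,\xi_{i-1}$. If the first two conditions hold, the rest of $u$ is uniform on a sphere of radius at least $1/2$ in $V_i^\perp$, and the component of $v_i$ in $V_i^\perp$ has length at least $1/2$. A coordinate of a random unit vector in dimension between $3$ and $m$ has density at most $\sqrt m/2$. So $\ip u{v_i}$ has density at most $2\sqrt m$, and $\xi_i=1$ with conditional probability at most $0.08$. It follows that, for uniform $u$,
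\[
\E\exp\Bigl(\sum_i\xi_i\Bigr)\le\bigl(1+0.08(e-1)\bigr)^r\le e^{0.14r}.
\]
Applying~\eqref{eq:gibbs} to the true law of $u$ given $(\Pi,v_1,\dots,v_r)$ yields $0.59r\le I(u;\Pi)+0.14r$. This contradicts $I(u;\Pi)\le m/10^4$.
\end{proof}

\section{Conclusions}

For the leading canonical vectors, $p$ rounds of interaction save the square of a Chebyshev polynomial over the quadratic cost of a sketch, and essentially nothing more. With $d^{2-\Omega(1)}$ bits of memory, no algorithm makes asymptotically fewer passes than Krylov methods for CCA, PCA, spectral low-rank approximation or least squares, in the parameter ranges stated above.

Three questions are not settled here. The bounds in Theorem~\ref{thm:main} differ by a factor $O(p^2\log n)$. Our streams come in a worst-case order, and we prove nothing for random order. Finally, Theorem~\ref{thm:value} requires accuracy of order $\eps/d$, and we do not know whether the same pass bound holds for estimating $\sigma_1$ only to within $\eps$.

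\end{document}
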